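\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[margin=2.5cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}{Remark}[theorem]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cC}{\mathcal C}
\newcommand{\cV}{\mathcal V}
\newcommand{\cP}{\mathcal P}
\newcommand{\cU}{\mathcal U}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\p}{\partial}
\newcommand{\ddb}{i\partial\bar\partial}
\newcommand{\vf}{\varphi}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\tr}{tr}
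\DeclareMathOperator*{\osc}{osc}

\begin{document}

\title{A cylinder theorem on K\"ahler--Einstein cusps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the geometry at infinity of the negative K\"ahler--Einstein metric near an arbitrary isolated log canonical singularity which is not log terminal. The metric is complete, and its end collapses to a canonical cylinder whose cross section is homeomorphic to the dual complex of the singularity. As an application, we prove a Liouville theorem for harmonic functions, with an exponential gap given by the first eigenvalue of the cross section.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper describes a large class of K\"ahler--Einstein ends which collapse at several different rates and for which no model metric is available. These are the ends created by isolated log canonical singularities. We identify their limit at infinity in every dimension, and use it to study harmonic functions.

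\subsection{Background}

Collapsing ends are usually understood through an explicit model. The basic example is the Calabi ansatz on a line bundle over a compact Calabi--Yau manifold. Sun and Zhang \cite{SZ2} separated variables on its Ricci-flat version to prove the Liouville theorem needed for their study of degenerations \cite{SZ1}, and they asked for an analytic theory on more general spaces with nonstandard collapsing at infinity. The same ansatz gives a K\"ahler--Einstein metric of negative scalar curvature near the vertex of a cone over a Calabi--Yau manifold. The two versions occur together in degenerations \cite{BiG,LLV}.

Such a vertex is the simplest case of the following situation. Let $(X,o)$ be a normal isolated singularity of dimension $n\geq2$ which is log canonical but not log terminal. Embed it in $\C^N$ with $o=0$, and set
\[
\rho=-\log|z|^2,\qquad U=\{\rho>a_0\}\ni o,\qquad U^*=U\setminus\{o\},
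\]
where $a_0$ is large. A generator $\Omega$ of a pluricanonical sheaf $\mathcal O(N_0K_X)$ defines a volume form $\mu=|\Omega|^{2/N_0}$ on $U^*$, which has infinite mass.

\begin{definition}[K\"ahler--Einstein cusp]\label{d:cusp}
A \emph{K\"ahler--Einstein cusp} on $(X,o)$ is a K\"ahler metric $\omega=\ddb\vf$, smooth on a neighborhood of $\overline U\setminus\{o\}$, such that
\begin{equation}\label{e:KE}
\omega^n=e^{\vf}\mu,\qquad \vf\geq-\epsilon\rho-C_\epsilon\quad\text{for every }\epsilon>0.
\end{equation}
\end{definition}

The equation says that $\Ric(\omega)=-\omega$. The lower bound holds for the canonical metrics of Berman--Guenancia on stable varieties \cite{BG,Song,DGG}, and for the local solutions of Datar--Fu--Song \cite{DFS}, which exist on every such singularity.

In dimension two, cusps are asymptotic to locally symmetric models \cite{DFS}. Sharp asymptotics for complex hyperbolic cusps are due to Fu--Hein--Jiang \cite{FHJ}. For general singularities, Di Nezza--Guedj--Guenancia \cite{DGG} bounded $\vf$ from below by a multiple of $-\log\rho$, and completeness was obtained in \cite{DFS} when $n=2$ or the singularity is smoothable. As far as we know, completeness in general, the exact order of $\vf$, and the shape of the end were all open.

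The answer involves a birational invariant. Take a log resolution of $(X,o)$, and let $\cC$ be the cone, with its vertex removed, over the dual complex of the divisors of log discrepancy zero. We call its link the \emph{dual complex of the singularity}. It is independent of the resolution up to PL homeomorphism \cite{dFKX}, and it has pure dimension \cite[Theorem 4.40]{Kol}. We write
\[
k=\dim\cC\in\{1,\dots,n\}.
\]
A cone over a Calabi--Yau manifold has $k=1$. For the hypersurface $z_0\cdots z_n+z_0^p+\dots+z_n^p=0$ with $p>n+1$, we have $k=n$ and the dual complex is $S^{n-1}$.

\subsection{Main results}

The first theorem gives the exact order of the volume form, and completeness.

\begin{theorem}\label{t:complete}
Every K\"ahler--Einstein cusp satisfies
\[
\vf=-(n+k)\log\rho+O(1),\qquad |\nabla\vf|_\omega\leq C.
\]
In particular, $\omega$ is complete towards $o$.
\end{theorem}

Our main result identifies the geometry at infinity. Let $\mathbf r$ denote the distance to a fixed point, and put
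\[
h=n\Big(\frac{2}{n+k}\Big)^{1/2}.
\]

\begin{theorem}\label{t:cylinder}
There are a function $\Phi$ on $\cC$ and a compact length space $(\Sigma,d_\Sigma)$ with a finite measure $\nu_\Sigma$, depending only on $(X,o,\mu)$, such that every K\"ahler--Einstein cusp on $(X,o)$ has the following properties.
\begin{enumerate}
\item If $p_i\to o$, then $(U^*,\omega,\rho(p_i)^n\omega^n,p_i)$ subconverges in the pointed measured Gromov--Hausdorff sense to the cylinder
\[
\big(\R\times\Sigma,\ ds^2+d_\Sigma^2,\ e^{-hs}ds\otimes\nu_\Sigma\big).
\]
Only the base point depends on the subsequence.
\item $\Sigma$ is bi-H\"older homeomorphic to the dual complex, and has Hausdorff dimension $k-1$.
\item As $T\to\infty$, the function $\vf+(n+k)\log T$ converges on $\cC$ to $\Phi$ at the scale $\rho\sim T$ (Definition \ref{d:conv}). The function $\Phi$ is convex on each cone, and $\Phi(\lambda v)=\Phi(v)-(n+k)\log\lambda$.
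\item The cylinder is canonically identified with $\cC$, with $s=-\Phi/\sqrt{2(n+k)}$. For almost every $v\in\cC$, we have $D^2\Phi(v)>0$, and the distance $d$ of the cylinder satisfies
\begin{equation}\label{e:hessian}
d(v,v+e)^2=\tfrac12D^2\Phi(v)(e,e)+o(\|e\|^2).
\end{equation}
\item $\mathbf r\sim(\frac{n+k}2)^{1/2}\log\rho$, and $T^n\int_{\{\rho>T\}}\omega^n$ has a finite positive limit.
\end{enumerate}
\end{theorem}

\begin{remark}
A cusp of Tsuchihashi \cite{Ts} is a quotient of a tube domain over a convex cone. There $\Phi$ is the Cheng--Yau potential \cite{CY}, and $\Sigma$ is a quotient of a hyperbolic affine sphere. Theorem \ref{t:cylinder} produces a singular version of this structure on every dual complex. It is a negatively curved analogue of the picture proposed by Kontsevich--Soibelman \cite{KS} for Calabi--Yau degenerations.
\end{remark}

\begin{remark}
No bound on the sectional curvature is assumed, and we do not claim smooth convergence. We also do not treat non-isolated singularities.
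\end{remark}

Let $\lambda_1>0$ be the first nonzero eigenvalue of $(\Sigma,d_\Sigma,\nu_\Sigma)$, with $\lambda_1=\infty$ when $k=1$. Set
\[
\gamma_\pm=\frac h2\pm\Big(\frac{h^2}4+\lambda_1\Big)^{1/2}.
\]
The next theorem is the counterpart for cusps of the Liouville theorems in \cite{SZ2}.

\begin{theorem}\label{t:liouville}
Let $u$ be a harmonic function on a K\"ahler--Einstein cusp, with zero flux through the link. If $u=O(e^{\gamma\mathbf r})$ for some $\gamma<\gamma_+$, then there is a constant $c$ such that $u=c+O(e^{\gamma'\mathbf r})$ for every $\gamma'>\gamma_-$.

In particular, if a connected complete Riemannian manifold is isometric to a K\"ahler--Einstein cusp outside a compact set, then every harmonic function on it of growth $O(e^{\gamma\mathbf r})$, $\gamma<\gamma_+$, is constant.
\end{theorem}

The main difficulty is to show that distinct points of $\cC$ stay apart in the limit. Two tools are used for this. One is the existence of $\omega$-plurisubharmonic cutoff functions at all small scales, with constants that do not degenerate under collapsing (Lemma \ref{l:cutoff}). The other is an inequality of Pr\'ekopa type on $\cC$ (Theorem \ref{t:prekopa}). It plays the role that convexity of the domain has in Caffarelli's theory of the real Monge--Amp\`ere equation.

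Section \ref{s:psh} develops a compactness theory for plurisubharmonic functions near $o$. Theorem \ref{t:complete} is proved in Section \ref{s:volume}, and $\Phi$ is constructed in Section \ref{s:potential}. In Section \ref{s:cutoff} we map $\cC$ onto any limit space, and in Section \ref{s:harnack} we show that this map is a homeomorphism. Sections \ref{s:cylinder} and \ref{s:liouville} contain the proofs of Theorems \ref{t:cylinder} and \ref{t:liouville}. The Riemannian facts (A1)--(A4) that we use are collected in Appendix \ref{s:appendix}.

We use the following conventions.
\begin{itemize}
\item Metrics are normalized by $\Delta u=2\tr_\omega\ddb u$ and $|\nabla u|^2=2|\p u|^2$.
\item We write psh for plurisubharmonic. An $\omega$-psh function satisfies $\omega+\ddb u\geq0$, and hence $\Delta u\geq-2n$.
\item The constants $c,C>0$ may change from line to line. The sets $\{\rho>T\}$ contain $o$.
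\end{itemize}

\section{Plurisubharmonic functions at logarithmic scales}\label{s:psh}

By Artin's algebraization theorem and resolution of singularities, we may assume that $X\subset\mathbb P^N$ is projective and that $o$ is its only singular point. Put $X^\circ=X\cap\C^N$, and let $\fm$ be the ideal of $o$. Fix a projective log resolution $\pi:Y\to X$ of $\fm$ which is an isomorphism away from $o$. Let $E_i$ be the exceptional divisors and $A_i\geq0$ their log discrepancies. We may assume that $-D$ is $\pi$-ample for some $D=\sum e_iE_i$ with all $e_i>0$. Let $dV$ be a smooth volume form on $Y$, and $\theta=\pi^*\ddb\log(1+|z|^2)$.

Let $\cV\supset\cC$ be the cone over the dual complex of all the $E_i$, with its vertex removed. A cone $\sigma\cong\R^l_{\geq0}$ corresponds to a component of an intersection of $l$ divisors. We cover the part of this component that lies on no other divisor by countably many charts $(w_1,\dots,w_l,y)$, in which the divisors are $\{w_j=0\}$ and $y$ ranges over the unit polydisc. A point $v\in\sigma$ defines the valuation
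\[
v(f)=\min\{\alpha\cdot v: w^\alpha y^\gamma\text{ occurs in }f\text{ for some }\gamma\}.
\]
We write $|v|=v(\fm)$. For $v$ in the interior of $\sigma$, set
\[
\iota_{T,v}(\zeta,y)=(e^{-Tv_1/2}\zeta_1,\dots,e^{-Tv_l/2}\zeta_l,y),\qquad \zeta\in(\C^*)^l .
\]
Let $K_0=\{\frac12\leq|\zeta_j|\leq2,\ |y|\leq\frac12\}$. For a regular function $f\neq0$ and a compact set $K\supset K_0$, Taylor expansion and Cauchy's inequalities give
\begin{equation}\label{e:taylor}
\sup_K\log|f|^2\circ\iota_{T,v}=-Tv(f)+O(1),\qquad
\log|f|^2\leq-\rho\min_{|v|=1}v(f)+O(1)\ \text{ on }U.
\end{equation}

\begin{definition}\label{d:conv}
Let $T_i\to\infty$. Functions $\psi_i$ \emph{converge at the scales $T_i$} to a function $\psi$ on $\cV$, or on a subset of $\cV$, if $\psi_i\circ\iota_{T_i,v}\to\psi(v)$ in $L^1_{loc}$ for every $v$ in this set and every corresponding chart. We then write $\psi_i\to\psi$.
\end{definition}

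Choose a map $\Log:U^*\to\cV\cup\{0\}$ which equals $(-\log|w_j|^2)_j+O(1)$ in local coordinates, and set $\Log_T=T^{-1}\Log$ and $\mu_T=T^{-k}\mu$. Locally on $Y$, the measure $\mu$ is a positive continuous multiple of $\prod|w_j|^{2A_j-2}dV$. A computation in polar coordinates, as in \cite{BJ}, gives
\[
\mu(U\cap\{\rho\leq T\})\leq CT^k,\qquad (\Log_T)_*\mu_T\rightharpoonup\mu_\cC .
\]
Here $\mu_\cC$ is a positive multiple of Lebesgue measure on each $k$-dimensional cone of $\cC$, and its support is $\cC$. Up to an arbitrarily small error, the mass of $\mu_T$ on $\{aT\leq\rho\leq a'T\}$ lies in finitely many charts of these cones. By Fubini's theorem, if $\psi_i\to\psi$ and $\psi$ is continuous, then $\psi_i-\psi\circ\Log_{T_i}\to0$ in $\mu_{T_i}$-measure on every such region.

A \emph{Fubini--Study function} on $\cV$ and its \emph{lifts} to $X^\circ$ are
\[
\psi(v)=\max_j\Big(c_j-\frac{v(f_j)}m\Big),\qquad
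\psi_T=\max_j\Big(c_j+\frac{\log|f_j|^2}{mT}\Big),
\]
where $m\in\mathbb N$, $c_j\in\R$, and the $f_j$ are finitely many regular functions. By \eqref{e:taylor} and Hartogs' lemma, $\psi_T\to\psi$. Let $\cP$ be the set of locally uniform limits of Fubini--Study functions. It is a convex set, and its elements are convex on each cone.

We use Izumi's theorem and its refinement \cite[Theorem A]{BFJ}. They state that
\begin{equation}\label{e:izumi}
|v|\ord_of\leq v(f)\leq C|v|\ord_of,\qquad v\mapsto v(f)\text{ is }(C\ord_of)\text{-Lipschitz}.
\end{equation}
For a term $\ell=c-v(f)/m$, we have $\ell(\frac23v_0)-\ell(v_0)=v_0(f)/3m$. This proves the next lemma.

\begin{lemma}\label{l:lip}
If a term $\ell$ satisfies $\ell(\frac23v_0)-\ell(v_0)\leq\delta$, then $\ell$ is $(C\delta/|v_0|)$-Lipschitz and $\ell(v)\geq\ell(v_0)-C\delta|v|/|v_0|$. In particular, a locally uniformly bounded subset of $\cP$ is locally equi-Lipschitz.
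\end{lemma}

It is convenient to extend local psh functions to $Y$. For $\Lambda\in\mathbb N$, let $\cL(\Lambda,T)$ be the set of psh functions $\psi$ on $X^\circ$ for which
\[
\psi^\flat=\psi-\tfrac\Lambda T\log(1+|z|^2)
\]
is bounded. Then $\psi^\flat$ is a bounded $\frac\Lambda T\theta$-psh function on $Y$. In particular, all mixed Monge--Amp\`ere measures of such functions have mass $(\Lambda/T)^n\int_Y\theta^n$.

Suppose that $\psi$ is psh on $\{\rho>aT\}$, with $|\psi|\leq A$, and that $\Lambda\geq3A/a$. Then
\begin{equation}\label{e:ext}
\max\{\psi,\ -A+\Lambda(2a-\rho/T)\}
\end{equation}
extends by its second entry to an element of $\cL(\Lambda,T)$, which equals $\psi$ on $\{\rho\geq2aT\}$. We call it an \emph{extension} of $\psi$.

The Skoda--Tian inequality on $Y$ gives $\alpha_0>0$ such that $\int_Ye^{-\alpha_0(u-\sup u)}dV\leq C$ for all $\theta$-psh $u$. Since $\mu\leq e^{C\rho}dV$ on $U$, every $\psi\in\cL(\Lambda,T)$ satisfies
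\begin{equation}\label{e:skoda}
\mu\big(U\cap\{\rho\leq aT\}\cap\{\psi^\flat<\sup\psi^\flat-t\}\big)\leq Ce^{(Ca-\alpha_0t/\Lambda)T}.
\end{equation}

The next proposition is a version of Demailly's approximation. It is close to an argument of Y. Li \cite{Li} for degenerating families. We write $\rho_+=\max(\rho,0)$.

\begin{proposition}\label{p:global}
Let $T_i\to\infty$ and $\psi_i\in\cL(\Lambda,T_i)$, with $|\psi_i^\flat|\leq A$. After passing to a subsequence, $\psi_i\to\psi\in\cP$. Moreover, for each $\eta>0$ there is a Fubini--Study function $\psi'$, with $|c_j|\leq A$ and $\psi'_T\in\cL(\Lambda,T)$, such that
\[
|\psi'-\psi|\leq\eta(1+|v|),\qquad \psi_i\leq\psi'_{T_i}+\eta(1+\rho_+/T_i)\quad\text{for large }i.
\]
\end{proposition}

\begin{proof}
Choose $m_0,m_1$ so that $\pi^*\mathcal O(m_0\Lambda)-m_1D$ is sufficiently ample. On $H_m=H^0(X,\mathcal O((m+m_0)\Lambda))$, consider the norms
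\[
\|f\|_i^2=\int_Y|f|^2_{FS}\,e^{-mT_i\psi_i^\flat}dV .
\]
Apply the Ohsawa--Takegoshi theorem for extension from a point \cite{Dem}, and multiply by the section defining $m_1D$. For each $p\neq o$ we get $f\in H_m$ with
\begin{equation}\label{e:OT}
\|f\|_i\leq1,\qquad \log|f(p)|^2_{FS}\geq mT_i\psi_i^\flat(p)-C-C\rho_+(p).
\end{equation}
The constant $C$ is independent of $p$, $i$ and $m$.

For $0\neq\xi\in H_m^*$, put $\fn(\xi)=\limsup_iT_i^{-1}\log\|\xi\|_i^2$, using the dual norms. Then $|\fn|\leq mA$, the function $\fn$ is invariant under scalars, and $\fn(\xi+\xi')\leq\max(\fn(\xi),\fn(\xi'))$. Its sublevel sets form a flag. Choose a basis $\xi_j$ adapted to this flag, and let $f_j$ be the dual basis. Thus $\fn(\xi)\geq\fn(\xi_j)$ whenever $\xi(f_j)\neq0$. Define
\[
\psi^{(m)}(v)=\max_j\frac{\fn(\xi_j)-v(f_j)}{m+m_0}.
\]
Expanding the section in \eqref{e:OT} as $\sum\xi_j(f)f_j$, we find for large $i$ that
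\begin{equation}\label{e:upper}
\psi_i\leq\psi^{(m)}_{T_i}+\frac Cm(1+\rho_+/T_i).
\end{equation}

Let $\xi_{\alpha\gamma}(f)$ be the coefficient of $w^\alpha y^\gamma$ in a chart. There are countably many such functionals, for all $m$ and all charts. We may assume that the subsequence was chosen at the start so that each $\fn(\xi_{\alpha\gamma})$ is a true limit. Cauchy's inequality gives
\[
|\xi_{\alpha\gamma}(f)|^2e^{-T_i\alpha\cdot v}\leq C_{\alpha\gamma}\exp\Big(CT_i|v|+mT_i\sup_{K_0}\psi_i^\flat\circ\iota_{T_i,v}\Big)\|f\|_i^2
\]
for large $i$. Apply this to a monomial that computes $v(f_j)$. We obtain
\begin{equation}\label{e:lower}
\psi^{(m)}(v)\leq\liminf_i\sup_{K_0}\psi_i\circ\iota_{T_i,v}+\frac Cm(1+|v|).
\end{equation}
By \eqref{e:taylor}, \eqref{e:upper} and \eqref{e:lower}, the $\psi^{(m)}$ converge to some $\psi$, with error at most $C(1+|v|)/m$. Also $\sup_K\psi_i\circ\iota_{T_i,v}\to\psi(v)$ for every compact $K\supset K_0$. By Hartogs' lemma and the maximum principle, every $L^1_{loc}$ limit of $\psi_i\circ\iota_{T_i,v}$ is the constant $\psi(v)$.
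\end{proof}

\begin{proposition}\label{p:local}
Let $T_i\to\infty$, and let $\psi_i\leq0$ be psh on $\{\rho>T_i\}$, with $\sup_{\{\rho\geq4T_i\}}\psi_i\geq-1$. Then a subsequence converges on $\{|v|>2\}$ to a locally uniform limit $\psi$ of Fubini--Study functions. Moreover $\psi\geq-C|v|$, where $C$ depends only on the resolution.
\end{proposition}

\begin{proof}
Apply Proposition \ref{p:global} to extensions of $\max(\psi_i,-A)$. Let $\psi^A$ be the limit, and let $\psi'$ be the function given by $\eta=\frac15$. Then $\psi'\leq1$ on $\{2<|v|\leq4\}$. The supremum in the hypothesis is attained on $\{\rho=4T_i\}$. So \eqref{e:taylor} gives a point $v_0$ with $|v_0|=4$ and $\psi'(v_0)\geq-2$. Lemma \ref{l:lip} now shows that $\psi^A\geq-C|v|$ on $\{|v|>2\}$, with $C$ independent of $A$. Hence the truncation has no effect on the limit where $C|v|<A$. Let $A\to\infty$ and take a diagonal subsequence.
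\end{proof}

We can apply this at the scales $aT_i$ for all small $a$. Thus, if psh functions are uniformly bounded above on each $\{\rho>aT_i\}$, and their suprema on one such set are bounded below, then they subconverge on $\cV$ to an element of $\cP$.

\begin{corollary}\label{c:sup}
Let $\psi$ be psh on $U$. Put $M(T)=\sup_{\{\rho\geq T\}}\psi$ and $\delta(T)=M(T)-M(4T)+1$. There are $C$ and $T_0$, independent of $\psi$, such that
\begin{gather}
\mu\big(\{4T\leq\rho\leq8T\}\cap\{\psi>M(T)-C\delta(T)\}\big)\geq T^k/C\quad\text{for }T\geq T_0,\label{e:mass}\\
e^\psi\leq C\rho^{-k}\int_Ue^\psi d\mu\quad\text{on }\{\rho\geq T_0\}.\label{e:sup}
\end{gather}
\end{corollary}

\begin{proof}
The first inequality follows by contradiction, on applying Proposition \ref{p:local} to $(\psi-M(T))/\delta(T)$. For the second, let $m(T)=M(T)+k\log T-\log\int_Ue^\psi d\mu$. By \eqref{e:mass}, $m(T)\leq C_1\delta(T)$ for some $C_1>1$. Since $\delta(T)=m(T)-m(4T)+\mathrm{const}$, we get
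\begin{equation}\label{e:recursion}
m(4T)\leq(1-C_1^{-1})\,m(T)+C.
\end{equation}
The submean value inequality near $\{\rho=T_0\}$ bounds $m(T_0)$ from above. Hence $m(4^jT_0)\leq C$ for all $j$, and \eqref{e:sup} follows because $M$ is nonincreasing.
\end{proof}

\section{The volume form: uniform estimates and completeness}\label{s:volume}

In this section we prove Theorem \ref{t:complete}. We start with a subsolution.

\begin{lemma}\label{l:model}
After shrinking $U$, there is a smooth function $\vf_0=-(n+k)\log\rho+O(1)$ on $\overline U\setminus\{o\}$ such that $\omega_0=\ddb\vf_0$ satisfies $\omega_0^n\geq e^{\vf_0}\mu$ and $(n+k)\omega_0\geq i\p\vf_0\wedge\bar\p\vf_0$.
\end{lemma}

\begin{proof}
Let $s_i$ define $E_i$, and put $x_i=-\log|s_i|^2$. Choose the Hermitian metrics so that $x_i\geq1$ and $\omega_Y=-\ddb\sum e_ix_i$ extends to a K\"ahler form near $\pi^{-1}(\overline U)$. For small $\eta>0$, set
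\[
\varrho=\sum e_ix_i-\eta\Big(\sum x_i^2\Big)^{1/2}-\eta\sum_{0<A_i<1}e^{-A_ix_i},\qquad \vf_0=-(n+k)\log\varrho-C.
\]
Then $\varrho$ is comparable to $\rho$, and $-\ddb\varrho\geq\omega_Y/2$. This gives the second inequality. The Hessian of $(\sum x_i^2)^{1/2}$ is comparable to $\rho^{-1}$ orthogonally to the radial direction, and the term $i\p\varrho\wedge\bar\p\varrho/\varrho^2$ controls that direction. Therefore
\[
C\omega_0\geq\frac{\omega_Y}\rho+\sum_i\frac{i\p x_i\wedge\bar\p x_i}{\rho^2}+\sum_{0<A_i<1}\frac{|s_i|^{2A_i}}{\rho}\,i\p x_i\wedge\bar\p x_i .
\]
In local coordinates, $C\omega_0$ thus dominates a diagonal form. Its coefficient in the direction $w_j$ is $\rho^{-2}|w_j|^{-2}$ if $A_j=0$, and $\rho^{-1}|w_j|^{2A_j-2}$ if $A_j>0$. Its coefficients in the directions $y$ are $\rho^{-1}$. At most $k$ divisors with $A_j=0$ pass through any point, so $\omega_0^n\geq c\rho^{-n-k}\mu$.
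\end{proof}

\begin{remark}
Any metric with $\Ric(\omega)=-\omega$ which is complete towards $o$ is a cusp in the sense of Definition \ref{d:cusp}. Indeed $u=\vf_0-\vf$ satisfies $\Delta u\geq2n(e^{u/n}-1)$, and so is bounded above by the maximum principle of Cheng and Yau.
\end{remark}

Let $\psi$ be a smooth psh function on $\overline U\setminus\{o\}$, bounded above, with $(\ddb\psi)^n\geq e^\psi\mu$. By \eqref{e:KE}, the function $\psi-\epsilon\rho-\vf$ tends to $-\infty$ at $o$. At an interior maximum we have $\ddb\psi\leq\omega$, and hence $\psi\leq\vf$. Letting $\epsilon\to0$ gives the comparison principle
\begin{equation}\label{e:comparison}
\psi-\vf\leq\max\big\{0,\ \sup_{\p U}(\psi-\vf)\big\}.
\end{equation}

\begin{proposition}\label{p:C0}
We have $\vf=-(n+k)\log\rho+O(1)$.
\end{proposition}

\begin{proof}
The lower bound follows from Lemma \ref{l:model} and \eqref{e:comparison}. Since $X$ is normal, $\vf$ extends to a psh function on $U$. Define $M$ and $\delta$ as in Corollary \ref{c:sup}. Truncate $(\vf-M(T))/\delta(T)$ from below at a large fixed constant, and extend it by \eqref{e:ext}. The extension has Monge--Amp\`ere mass at most $CT^{-n}$. On the set in \eqref{e:mass}, its Monge--Amp\`ere measure is $\delta(T)^{-n}e^\vf\mu$. Hence
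\[
e^{M(T)-C\delta(T)}\,T^k\leq C\delta(T)^nT^{-n}.
\]
So $m(T)=M(T)+(n+k)\log T$ satisfies $m(T)\leq C_1\delta(T)$. This gives \eqref{e:recursion} again, and $m$ is bounded above.
\end{proof}

From now on we write
\[
\vf_T=\vf+(n+k)\log T,\qquad \nu_T=T^n\omega^n=e^{\vf_T}\mu_T,\qquad H=|\p\vf|^2_\omega .
\]
The next rough bound uses the second differences of Bedford--Taylor \cite{BT}.

\begin{lemma}\label{l:rough}
We have $H\leq e^{C\rho}$.
\end{lemma}

\begin{proof}
Let $\xi$ be a holomorphic vector field near $\overline U$ which vanishes at $o$, and let $g_t$ be the flow of its real or imaginary part. Then $g_t^*\Omega/\Omega$ is a unit, so $g_t^*\mu=e^{j_t}\mu$, where $j_t$ is pluriharmonic and has bounded $t$-derivatives. The function $\vf^t=\vf\circ g_t+j_t$ solves the same equation as $\vf$. By concavity of $\log\det$, the average $\frac12(\vf^t+\vf^{-t})$ is a subsolution. So \eqref{e:comparison} gives
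\[
\vf^t\leq\vf+C|t|,\qquad \vf^t+\vf^{-t}\leq2\vf+Ct^2.
\]
It follows that $|\xi\vf|\leq C$ and $|\xi|^2_\omega\leq C$.

The tangent sheaf is coherent, so finitely many such fields span the tangent spaces of $\overline U\setminus\{o\}$. They lift meromorphically to $Y$. By the Nullstellensatz, every $\omega_Y$-unit vector is a combination of them with coefficients at most $e^{C\rho}$. Thus $|d\vf|_{\omega_Y}\leq e^{C\rho}$ and $\omega\leq e^{C\rho}\omega_Y$. The equation then gives $\omega\geq e^{-C\rho}\omega_Y$, and the lemma follows.
\end{proof}

The last step uses that the flux of $\rho$ tends to zero at $o$. A related observation is used for log terminal singularities in \cite{CCHSTT}.

\begin{proof}[Proof of Theorem \ref{t:complete}]
Let $\Delta'=\frac12\Delta$ and $a=|\nabla^{2,0}\vf|$. Bochner's formula gives $\Delta'H=a^2+n-H$, and we have $|\p H|^2\leq(a+1)^2H$. Where $H\geq2$, it follows that
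\begin{align*}
\Delta'\Big(\log H+\frac1H\Big)&\geq\Big(\frac1H-\frac1{H^2}\Big)(a^2+n-H)-\Big(\frac1H-\frac2{H^2}\Big)(a+1)^2\\
&\geq-1+\frac{a^2}{H^2}-\frac{2a+1}H\geq-3 .
\end{align*}
The function $u=\vf_0-\vf$ is bounded by Proposition \ref{p:C0}. By Lemma \ref{l:model},
\[
\Delta'e^u=e^u(\tr_\omega\omega_0-n+|\p u|^2)\geq cH-C .
\]
Let $f=(\log H+H^{-1}+e^u-C_1)_+$ where $H\geq2$, and $f=0$ elsewhere. For large $C_1$, the function $f$ is subharmonic and vanishes near $\p U$. By Lemma \ref{l:rough}, $f\leq C\rho$.

Let $\chi$ be a fixed cutoff function of $\rho/T$, equal to $1$ for $\rho\leq T$ and to $0$ for $\rho\geq2T$. Then $i\p\chi\wedge\bar\p\chi\leq C\ddb(-\log\rho)$. Near $\{T\leq\rho\leq2T\}$, both $-\log(\rho/T)$ and $\vf_T$ agree with elements of $\cL(\Lambda,T)$, where $\Lambda$ is independent of $T$. Hence $\int|\nabla\chi|^2\omega^n\leq CT^{-n}$. Testing $\Delta f\geq0$ against $\chi^2f^{1/2}$, we obtain
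\[
\int\chi^2|\nabla f^{3/4}|^2\omega^n\leq C\int f^{3/2}|\nabla\chi|^2\omega^n\leq CT^{3/2-n}\to0 .
\]
Thus $f=0$, and $H$ is bounded. Since $\vf\to-\infty$ at $o$, every path to $o$ has infinite length.
\end{proof}

\section{The limit potential: uniqueness and homogeneity}\label{s:potential}

By Propositions \ref{p:local} and \ref{p:C0}, every sequence $\vf_{T_i}$ subconverges to an element of $\cP$. We now show that its restriction to $\cC$ is unique.

Fix $0<2a<a'$, and put $R_T=\{aT<\rho<a'T\}$ and $\Lambda=\lceil C_1/a\rceil$, where $C_1$ is a large constant. By \cite{EGZ}, there is a unique $g_T\in\cL(\Lambda,T)$ with
\begin{equation}\label{e:aux}
T^n(\ddb g_T)^n=e^{g_T}1_{R_T}\,\mu_T .
\end{equation}

\begin{lemma}\label{l:aux}
For fixed $a,a'$ and large $T$, the functions $g_T^\flat$ are uniformly bounded. Given $\eta\in(0,1)$, we can choose $a$ arbitrarily small, and then $a'$ arbitrarily large, so that for large $T$
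\[
(1-\eta)g_T-\eta(\rho/T+C)+n\log(1-\eta)\leq\vf_T\leq g_T\quad\text{on }R_T.
\]
Here $C$ is independent of $\eta$, $a$ and $a'$.
\end{lemma}

\begin{proof}
Let $C_0$ bound $|\vf+(n+k)\log\rho|$. On $\{\rho>aT/2\}$, consider
\[
\max\{\vf_T,\ -A,\ -(n+k)\log a-C_0+\Lambda(a-\rho/T)\}.
\]
If $C_1$ is large in terms of $C_0$, and $A$ is large in terms of $a'$, this function extends to an element of $\cL(\Lambda,T)$ which equals $\vf_T$ on $R_T$. It is a subsolution of \eqref{e:aux}, so it lies below $g_T$. This gives $\vf_T\leq g_T$ on $R_T$, and a lower bound for $g_T^\flat$.

By \eqref{e:skoda}, we have $g_T\geq\sup g_T^\flat-C$ on at least half of $\{aT<\rho<2aT\}$. This region has $\mu_T$-mass at least $ca^k$, while both sides of \eqref{e:aux} have mass at most $Ca^{-n}$. Hence
\begin{equation}\label{e:supg}
\sup g_T^\flat\leq-(n+k)\log a+C .
\end{equation}

Let $\psi$ be the left side of the asserted inequality, where $C$ is chosen so that $-\rho/T-C\leq\vf_T$. On $R_T$,
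\[
T^n(\ddb\psi)^n\geq(1-\eta)^ne^{g_T}\mu_T\geq e^\psi\mu_T .
\]
By \eqref{e:supg}, $\psi\leq\vf_T$ on $\{\rho=aT\}$ if $a$ is small. The same holds on $\{\rho=a'T\}$ if $a'$ is then taken large. The comparison principle on $R_T$ gives $\psi\leq\vf_T$.
\end{proof}

\begin{lemma}\label{l:variational}
All subsequential limits of $g_T$ agree on $\cC\cap\{a<|v|<a'\}$.
\end{lemma}

\begin{proof}
Let $\cE_T$ be the Monge--Amp\`ere energy on $\cL(\Lambda,T)$, normalized to vanish when $\psi^\flat=0$ and to have derivative $T^n(\ddb\psi)^n$. We use the following standard facts \cite{BBGZ}: the energy is nondecreasing and concave, and it is convex along psh families. By concavity, $g_T$ maximizes
\[
\cF_T(\psi)=\cE_T(\psi)-\int_{R_T}e^\psi d\mu_T .
\]
Suppose that $\psi'$ is a Fubini--Study function with $\psi'_T\in\cL(\Lambda,T)$. Then $T\psi'_T$ is jointly psh in the point and in a complex variable with real part $T$. So $T\cE_T(\psi'_T)$ is convex in $T$, and it has at most linear growth. Hence $\cF_T(\psi'_T)$ has a limit $\cF(\psi')$ as $T\to\infty$.

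Now let $g_{T_i}\to g$, with $|g_{T_i}^\flat|\leq A$, and take $\psi'$ from Proposition \ref{p:global}. For $T=T_i$, define $\tilde g\in\cL(\Lambda,T)$ by
\[
\tilde g^\flat=(1-\eta)g_T^\flat+\max\Big\{\frac{\eta\Lambda}T\log\frac{|z|^2}{1+|z|^2},\ -2A-1\Big\}.
\]
For large $i$ we have $\tilde g\leq\psi'_T+C\eta$ everywhere. The difference $\tilde g-g_T$ is uniformly bounded, and is $O(\eta)$ on $R_T$. The measure $T^n(\ddb\tilde g)^n$ dominates $(1-\eta)^nT^n(\ddb g_T)^n$, so it has mass $O(\eta)$ outside $R_T$. By concavity,
\[
\cE_T(\tilde g)-\cE_T(g_T)\geq\int(\tilde g-g_T)\,T^n(\ddb\tilde g)^n\geq-C\eta .
\]
Consequently,
\[
\limsup_i\cF_{T_i}(g_{T_i})\leq\cF(\psi')+C\eta\leq\liminf_{T\to\infty}\cF_T(g_T)+C\eta .
\]
This applies to a subsequence of every sequence. So $\cF_T(g_T)$ has a limit $\cF_\infty$, and $\cF(\psi')\geq\cF_\infty-C\eta$.

Let $\hat g$ be a second subsequential limit, with approximation $\hat\psi'$. Evaluate $\cF_T$ on $\frac12(\psi'_T+\hat\psi'_T)$, use the concavity of $\cE_T$, and let $T\to\infty$ and $\eta\to0$. We find
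\[
\int_{\{a<|v|<a'\}}\Big(\frac{e^g+e^{\hat g}}2-e^{(g+\hat g)/2}\Big)d\mu_\cC\leq0 .
\]
Both functions are continuous, so they agree on this part of $\cC$.
\end{proof}

\begin{proposition}\label{p:Phi}
As $T\to\infty$, $\vf_T$ converges on $\cC$ to a function $\Phi$ which is independent of $\omega$. It satisfies $\Phi(\lambda v)=\Phi(v)-(n+k)\log\lambda$.
\end{proposition}

\begin{proof}
Combine Lemmas \ref{l:aux} and \ref{l:variational}, and let $\eta\to0$. Two cusps can be compared with the same $g_T$, so they have the same limit. Homogeneity follows from $\iota_{\lambda T,v}=\iota_{T,\lambda v}$ and $\vf_{\lambda T}=\vf_T+(n+k)\log\lambda$.
\end{proof}

We set $\nu=e^\Phi\mu_\cC$ and $\cU=\{\psi|_\cC-\Phi:\psi\in\cP\}$.

\section{Plurisubharmonic cutoff functions and limit spaces}\label{s:cutoff}

The following lemma requires no lower bound on the volume.

\begin{lemma}\label{l:cutoff}
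Let $(M,\omega)$ be a K\"ahler $n$-fold with $\Ric\geq-\omega$. Suppose that $B_{4L}(p)$ is relatively compact, where $L\geq1$, and let $K$ be a closed set containing $M\setminus B_L(p)$. For $0<r\leq r_0(n)$, there is an $\omega$-psh function $u$ with $-r^2\leq u\leq0$ and $u|_K=-r^2$, such that
\[
\fint_{B_r(q)}|u|\leq C(n)\,r^2e^{-d(q,K)/2r}\qquad\text{for all }q\in B_L(p).
\]
\end{lemma}

\begin{proof}
Let $u$ be the largest $\omega$-psh function below $-r^2(1-d(\cdot,K)/r)_+$. It is at least $-r^2$. Write $\omega_u=\omega+\ddb u$. By balayage \cite{BT}, $\omega_u^n$ is carried by the contact set. So $|u|\,\omega_u^n$ is carried by $\{d(\cdot,K)\leq r\}$.

All integrals below are over $B_{L+r}(p)$, in which $du$ has compact support. Let $f$ be smooth with $|\nabla f|\leq1/r$, so that $i\p f\wedge\bar\p f\leq\omega/2r^2$. Let $w$ be either $-u$ or $2r^2+u$, so that $0\leq w\leq2r^2$. Put $S=\omega_u^j\wedge\omega^{n-1-j}$. Integration by parts and the Cauchy--Schwarz inequality give
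\begin{align*}
\int we^f\ddb w\wedge S&=-\int e^fi\p w\wedge\bar\p w\wedge S-\mathrm{Re}\int we^fi\p f\wedge\bar\p w\wedge S\\
&\leq\frac14\int w^2e^fi\p f\wedge\bar\p f\wedge S\leq\frac14\int we^f\omega\wedge S .
\end{align*}
For the two choices of $w$, the current $\ddb w$ equals $\omega-\omega_u$ and $\omega_u-\omega$ respectively. Iterating over $j$, we get
\[
\int|u|e^f\omega^n\leq2^n\int|u|e^f\omega_u^n,\qquad \int e^f\omega_u^n\leq2^{n+1}\int e^f\omega^n .
\]
By uniform approximation, these inequalities also hold for Lipschitz $f$. Write $d_q=d(q,\cdot)$. Use the first one with $f=-d_q/r$ and the second with $f=-d_q/2r$. Then
\[
\int_{B_r(q)}|u|\,\omega^n\leq Cr^2e^{-d(q,K)/2r}\int e^{-d_q/2r}\omega_u^n\leq Cr^2e^{-d(q,K)/2r}\int e^{-d_q/2r}\omega^n .
\]
For $r\leq r_0(n)$, the Bishop--Gromov inequality bounds the last integral by $C\int_{B_r(q)}\omega^n$.
\end{proof}

We return to the cusp. By Theorem \ref{t:complete}, $\log\rho$ has bounded oscillation on balls of bounded radius. The next proposition gives the converse. As in \cite{GPSS}, the volume bound comes from an $L^\infty$ estimate for the Monge--Amp\`ere equation.

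\begin{proposition}\label{p:diam}
If $T=\rho(p)$ is large, then $\nu_T(B_1(p))\geq c$. For fixed $a<a'$, the regions $\{aT\leq\rho\leq a'T\}$ have diameter bounded independently of $T$.
\end{proposition}

\begin{proof}
Apply Lemma \ref{l:cutoff} with $K$ the complement of $B_1(p)$. Fix $r$ so small that $\sup u\geq-r^2/2$. Let $\psi\in\cL(\Lambda,T)$ be an extension of $\max(\vf_T,-A)$ which equals $\vf_T$ on $B_2(p)$, where $A$ and $\Lambda$ are independent of $p$. Then $\psi'=\psi+u+r^2$ belongs to $\cL(\Lambda,T)$, and $\{\psi<\psi'\}\subset B_1(p)$.

We use Ko\l odziej's stability argument \cite{EGZ}. Let $\mathrm{Cap}$ be the Monge--Amp\`ere capacity of $\frac\Lambda T\theta$, normalized by $\mathrm{Cap}(Y)=1$. By \eqref{e:skoda},
\[
\int_{B_1(p)}e^{\sup g^\flat-g^\flat}d\nu_T\leq C\qquad\text{for all }g\in\cL(\Lambda,T).
\]
Together with the Alexander--Taylor inequality, this gives $\nu_T\leq C\,\mathrm{Cap}^2$ on subsets of $B_1(p)$. Put $V(t)=\nu_T\{\psi<\psi'-t\}$ for $t\geq0$. Since $\psi'^\flat$ is uniformly bounded, the comparison principle gives
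\[
\epsilon^n\,\mathrm{Cap}\{\psi<\psi'-t-C\epsilon\}\leq CV(t),\qquad0<\epsilon<1 .
\]
Thus $\epsilon^{2n}V(t+C\epsilon)\leq CV(t)^2$. By De Giorgi's lemma, $V$ vanishes beyond $CV(0)^{1/2n}$ if $V(0)$ is small. Since $\sup(\psi'-\psi)\geq r^2/2$, we conclude that $\nu_T(B_1(p))\geq V(0)\geq c$.

The unit neighborhood of $\{aT\leq\rho\leq a'T\}$ has bounded $\nu_T$-mass. So the region is covered by a bounded number of balls of radius $2$. It is connected because $X$ is normal, and the diameter bound follows.
\end{proof}

\begin{corollary}\label{c:well}
There are $L$, $r_0$ and $C$ with the following property. For $p$ close to $o$ and $r\leq r_0$, there is an $\omega$-psh function $w$ with $-r^2\leq w\leq0$, equal to $-r^2$ on $B_r(p)$ and to $0$ outside $B_L(p)$, such that
\begin{equation}\label{e:well}
\fint_{B_r(q)}|w|\leq Cr^2e^{-d(p,q)/2r}\qquad\text{for all }q .
\end{equation}
\end{corollary}

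\begin{proof}
Fix a smooth, compactly supported $\Gamma:\R\to[-1,0]$ such that $\Gamma(\vf-\vf(p))=-1$ on $B_1(p)$ for all $p$. The function $r^2\Gamma(\vf-\vf(p))$ is $\omega$-psh for small $r$, by Theorem \ref{t:complete}. It is supported in $B_L(p)$ for a fixed $L$, by Proposition \ref{p:diam}. Take its maximum with the function of Lemma \ref{l:cutoff} for $K=\overline{B_r(p)}\cup(U^*\setminus B_{3L}(p))$.
\end{proof}

We call $w$ a \emph{well of radius $r$} at $p$.

Now let $p_i\to o$ and $T_i=\rho(p_i)$. After passing to a subsequence, $(U^*,\omega,\nu_{T_i},p_i)$ converges to a pointed metric measure space $(W,d_W,\nu_W)$, with Borel approximations $G_i$. We may also assume that $\vf_{T_i}$ converges on $\cV$, and that $(\Log_{T_i},G_i)_*\nu_{T_i}$ converges to a measure $\Pi$ on $\cC\times W$. By Theorem \ref{t:complete} and Proposition \ref{p:diam}, the marginals of $\Pi$ are $\nu$ and $\nu_W$, and both projections are proper on its support.

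If $u_i$ are $\omega$-psh and uniformly bounded on each $B_R(p_i)$, then they subconverge to an element of $\cU$, by Proposition \ref{p:local}. Conversely, every $\psi-\Phi\in\cU$ is the limit of such a sequence. To see this, approximate $\psi$ by Fubini--Study functions $\psi^{(l)}$, and take $u_i=\max\{\psi^{(l)}_{T_i},-C(1+\rho/T_i)\}-\vf_{T_i}$ with $l\to\infty$ slowly. We pass to further subsequences without comment, since this does not change $W$ or $\Pi$.

\begin{proposition}\label{p:map}
The support of $\Pi$ is the graph of a continuous proper surjection $F:\cC\to W$.
\end{proposition}

\begin{proof}
Let $(v,x)$ lie in the support. Take wells of radius $r$ at points converging to $x$, and let $w\in\cU$ be their limit. Then $w=-r^2$ at $\Pi$-almost every point of $\cC\times B_r(x)$. By continuity, $w(v)=-r^2$. By Lemma \ref{l:lip}, $w\leq-r^2/2$ on the Euclidean ball $N_r\subset\cC$ of radius $cr^2$ about $v$. Summing \eqref{e:well} over a cover by $r$-balls with bounded overlap, we obtain
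\[
\Pi\big(N_r\times\{d_W(x,\cdot)>\delta\}\big)\leq Ce^{-\delta/2r}.
\]
Suppose that $(v,x')$ also lies in the support, with $d_W(x,x')>2\delta>0$. Adding the two estimates gives $cr^{2k}\leq\nu(N_r)\leq Ce^{-\delta/2r}$, which is false for small $r$. Hence the support is a graph. The remaining assertions hold because the projections are proper and the marginals have full support.
\end{proof}

Put $d(v,v')=d_W(F(v),F(v'))$. This is a continuous pseudometric on $\cC$, and $B_r(v)$ will denote its balls. Since $F_*\nu=\nu_W$, the measure $\nu$ satisfies the Bishop--Gromov inequality. The limit of wells is again called a well, and it satisfies \eqref{e:well} on $\cC$.

\begin{lemma}\label{l:mean}
Let $u\in\cU$, $v\in\cC$, $r\leq1$, $c\in\R$ and $\tau>0$. Then
\begin{gather}
e^{\tau u(v)}\leq C_{\tau r^2}\fint_{B_r(v)}e^{\tau u}d\nu,\qquad u(v)\leq c+C\fint_{B_r(v)}(u-c)_+d\nu+Cr^2,\label{e:mean}\\
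\fint_{B_r(v)}(M-u)\,d\nu\leq C\Big(M-\sup_{B_r(v)}u\Big)+Cr^2\quad\text{if }u\leq M\text{ on }B_{4r}(v).\label{e:weak}
\end{gather}
Moreover, let $u_i\to u$ as above and $q_i\to F(v)$. If $u\leq M$ on $B_R(v)$ and $R'<R$, then $u_i\leq M+o(1)$ on $B_{R'}(q_i)$.
\end{lemma}

\begin{proof}
For the last assertion, apply (A1) to $(u_i-M)_+$ on arbitrarily small balls. Next, $u$ is continuous and $\nu$ has full support, so $\liminf_i\sup_{B_r(q_i)}u_i\geq\sup_{B_r(v)}u$ for every $r$. With these two observations, the inequalities in (A1) pass to the limit.
\end{proof}

\section{A Pr\'ekopa inequality and the Harnack estimate}\label{s:harnack}

Lemma \ref{l:mean} bounds the values of $u\in\cU$ from above. To separate points we also need a bound from below.

The model is the following fact. If $u\leq0$ is convex on a convex body in $\R^k$ containing $b$, then $u\leq u(b)/2$ on a fraction at least $2^{-k}$ of the body. One proves this by contracting towards $b$. No such contraction is available on $\cC$. We replace it by the complex form of Pr\'ekopa's theorem, which goes back to Berndtsson \cite{Ber}.

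Let $\cP_0\subset\cP$ be the set of limits that occur in Proposition \ref{p:global}.

\begin{theorem}\label{t:prekopa}
Let $\psi_0,\psi_1,\psi_2\in\cP_0$, and suppose that $u_j=\psi_j-\psi_0\leq0$ on $\cC$. Let $b$ be an interior point of a $k$-dimensional cone of $\cC$, and let $\tau>0$. Then there is $\ell\in\cP$ such that $\varpi=e^{2\tau(\ell-\psi_0)}\mu_\cC$ is a probability measure and
\[
\varpi\Big\{u_j\leq\frac{u_j(b)}2+\frac{k+2}\tau\ \text{ for }j=1,2\Big\}\geq2^{-k-2}.
\]
\end{theorem}

The proof uses the optimal Ohsawa--Takegoshi theorem \cite{Bl,GZ} in the following form. If $\mathbb D$ is a disc with center $t_0$ and $\Psi$ is psh on $U\times\mathbb D$, then a holomorphic function $G$ on $U\times\{t_0\}$ has a holomorphic extension $\mathbf G$ with
\[
\fint_{\mathbb D}\int_U|\mathbf G|^2e^{-\Psi}d\mu\leq\int_U|G|^2e^{-\Psi(\cdot,t_0)}d\mu,
\]
provided the right side is finite. Indeed, the complement in $U$ of a hypersurface through $o$ is a Stein manifold whose canonical bundle is flat. The extension obtained there continues across the hypersurface by the $L^2$ bound, and across $o$ by normality. The next lemma is derived from this by the arguments of Berndtsson--P\u aun \cite{BP} and Guan--Zhou \cite{GZ}.

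\begin{lemma}\label{l:BP}
Let $\mathbb H\subset\C$ be a domain, $P:\mathbb H\to U^*$ a holomorphic map, and $0<\beta\leq1$. Let $\Psi$ be continuous and psh on $U\times\mathbb H$, and bounded over compact subsets of $\mathbb H$. Put
\[
Z(t)=\inf\Big\{\int_U|G|^{2\beta}e^{-\Psi(\cdot,t)}d\mu:\ G\in\mathcal O(U),\ G(P(t))=1\Big\}.
\]
Then $-\log Z$ is subharmonic.
\end{lemma}

\begin{proof}
Regular functions vanishing at $o$ have finite integral, so $0<Z<\infty$. By Montel's theorem and Fatou's lemma, $Z$ is lower semicontinuous.

Let $G$ be a competitor at $t_0$ with finite integral $J_0$, and let $\mathbb D\Subset\mathbb H$ be centered at $t_0$. For an extension $\mathbf G$, put $J(\mathbf G)=\fint_{\mathbb D}\int_U|\mathbf G|^{2\beta}e^{-\Psi}d\mu$. This is finite for the constant extension. Apply the extension theorem with the weight $\Psi+(1-\beta)\log|\mathbf G|^2$. By H\"older's inequality, the new extension satisfies $J(\mathbf G')\leq J_0^\beta J(\mathbf G)^{1-\beta}$. Iterating, we find extensions with $J(\mathbf G)\leq J_0+\epsilon$. The function $\log|\mathbf G(P(t),t)|$ is subharmonic and vanishes at $t_0$. So Jensen's inequality gives $\fint_{\mathbb D}\log Z\leq\log(J_0+\epsilon)$.
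\end{proof}

\begin{proof}[Proof of Theorem \ref{t:prekopa}]
We may assume that $\psi_0(b)=0$. Put $u_0=0$, and define
\[
Q=\max_{0\leq j\leq2}\big(2u_j-u_j(b)\big)\geq0,\qquad I(\tau)=\inf\Big\{\int e^{\tau(\ell-\psi_0)}d\mu_\cC:\ \ell\in\cP,\ \ell(b)=0\Big\}.
\]

\emph{Step 1.} The infimum may be taken over functions of the form
\begin{equation}\label{e:term}
\ell(v)=\frac{b(f)-v(f)}m,\qquad f\in\fm,
\end{equation}
and the same is true with any bounded weight in the integral. Indeed, approximate $\ell$ by Fubini--Study functions. By Lemma \ref{l:lip}, the terms that realize the maximum at $b$ are equi-Lipschitz. They subconverge to a function which is at most $\ell$ and vanishes at $b$. Add $\eta(b(g)-v(g))$ to them, where $0\neq g\in\fm$ and $\eta>0$ is a small rational number, and use dominated convergence.

By \eqref{e:izumi}, every function \eqref{e:term} is nonnegative on $\{|v|\leq c|b|\}$. Hence $0<I(\tau)<\infty$. Replacing $\ell$ by $\frac12(\ell+\psi_0)$ shows that $I(2\tau)\leq I(\tau)$.

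\emph{Step 2.} We claim that every $\ell\in\cP$ with $\ell(b)=0$ satisfies
\begin{equation}\label{e:prekopa}
I(\tau)\leq2^kJ,\qquad\text{where }J=\int e^{2\tau(\ell-\psi_0)-\tau Q}d\mu_\cC .
\end{equation}
We may assume that $\ell$ has the form \eqref{e:term}. Approximate $\psi_j-\psi_j(b)$ by the Fubini--Study functions $\hat\psi_j$ of Proposition \ref{p:global}, normalized by $\hat\psi_j(b)=0$. For large $T$, their lifts are bounded on $U$ independently of the approximation. For $t\in\C$ with $S=\mathrm{Re}\,t>T/2$, set
\[
\Psi(\cdot,t)=\max_{0\leq j\leq2}\Big(\frac{\tau S}T\,\hat\psi_{j,S}+\tau u_j(b)\Big),\qquad \beta=\frac\tau{mT}.
\]
This function is jointly psh. As $T\to\infty$ and the approximation improves, $\Psi$ tends on $\cC$ to $\tau\psi_0$ at the scale $S=T$, and to $2\tau\psi_0+\tau Q$ at the scale $S=2T$.

In a chart for $b$, let $(\zeta,y)\in K_0$ maximize $|f|\circ\iota_{2T,b}$. Put
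\[
P(t)=(e^{-b_1t/2}\zeta_1,\dots,e^{-b_kt/2}\zeta_k,y)\in\iota_{S,b}(K_0).
\]
On a fixed neighborhood of $K_0$, the function $\Psi\circ\iota_{S,b}$ is bounded above uniformly in $t$, by \eqref{e:taylor} and $\hat\psi_j(b)=0$. On the same set, $\iota_{S,b}^*\mu$ is uniformly comparable to Lebesgue measure. \emph{This is where we use that the log discrepancies vanish on $\cC$.} The submean value inequality now shows that $-\log Z$ is bounded above on the half plane. By Lemma \ref{l:BP} and the Phragm\'en--Lindel\"of principle,
\begin{equation}\label{e:PL}
\inf_{\mathrm{Re}\,t=T}Z(t)\leq Z(2T).
\end{equation}

Use $f/f(P(2T))$ as a competitor for $Z(2T)$. The integrand is at most $Ce^{-c\rho/T}$. So along a diagonal sequence of approximations and scales, $Z(2T)\leq(2T)^k(J+o(1))$. By \eqref{e:PL}, there are $t$ with $\mathrm{Re}\,t=T$ and psh functions $\ell_T=\frac\beta\tau\log|G|^2$ such that
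\[
\ell_T(P(t))=0,\qquad \int_Ue^{\tau\ell_T-\Psi(\cdot,t)}d\mu_T\leq2^kJ+o(1).
\]
Here $\Psi(\cdot,t)\leq C$, so \eqref{e:sup} gives $e^{\tau\ell_T}\leq C(\rho/T)^{-k}$. By Proposition \ref{p:local}, the $\ell_T$ subconverge to some $\ell'\in\cP$, and $\ell'(b)\geq0$ by Hartogs' lemma. Fatou's lemma gives $I(\tau)\leq\int e^{\tau(\ell'-\psi_0)}d\mu_\cC\leq2^kJ$, as claimed.

\emph{Step 3.} Since $I(2\tau)\leq I(\tau)$, we can choose $\ell$ with $\ell(b)=0$ and $\int e^{2\tau(\ell-\psi_0)}d\mu_\cC\leq2I(\tau)$. Let $\varpi$ be the normalized measure. By \eqref{e:prekopa}, $\int e^{-\tau Q}d\varpi\geq2^{-k-1}$. We have $e^{-\tau Q}\leq1$ everywhere, and $e^{-\tau Q}\leq2^{-k-2}$ outside the set in the statement. The theorem follows.
\end{proof}

\begin{proposition}[Harnack estimate]\label{p:harnack}
There are $C$, $R$ and $r_0$ with the following property. If $u\in\cU$, $b\in\cC$, $r\leq r_0$ and $u\leq M$ on $B_{Rr}(b)$, then
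\[
M-u(b)\leq C\fint_{B_r(b)}(M-u)\,d\nu+Cr^2 .
\]
\end{proposition}

\begin{proof}
By continuity and volume doubling, it suffices to treat interior points $b$ of $k$-dimensional cones. We may assume that $\delta=M-u(b)\geq4r^2$. Put $\eta=2r^2/\delta\leq\frac12$, and choose $q_i\to F(b)$ and $u_i\to u$.

We first localize $u$. Let $\chi_i$ be given by Lemma \ref{l:cutoff}, with radius $2r$ and with $K$ the complement of $B_{Rr/2}(q_i)$. By Lemma \ref{l:mean}, $u_i\leq M+\epsilon_i$ on $B_{3Rr/4}(q_i)$, where $\epsilon_i\to0$. On this ball, the function
\[
\max\{\tfrac12\chi_i+\eta(u_i-M-\epsilon_i),\ -2r^2\}
\]
is $\omega$-psh, and it extends by the constant $-2r^2$. Let $\tilde u$ be its limit, and let $\chi$ be the limit of $\chi_i$. Then $\tilde u\leq0$, $\tilde u(b)=-2r^2$, and
\begin{equation}\label{e:localized}
\fint_{B_r(b)}|\tilde u|\,d\nu\leq\fint_{B_r(b)}\big(\tfrac12|\chi|+\eta(M-u)\big)d\nu\leq Cr^2e^{-R/8}+\eta\fint_{B_r(b)}(M-u)\,d\nu .
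\end{equation}

Next let $w$ be a well at $b$ of radius $r_1=r/R_1$, where $R_1\geq1$ will be chosen. Let $\psi_0\in\cP_0$ be the limit of extensions of $\max(\vf_{T_i},-A)$ which equal $\vf_{T_i}$ on $B_{2L}(q_i)$. The functions approximating $w$ and $\tilde u$ are constant outside $B_L(q_i)$. Hence $\psi_0+w$ and $\psi_0+\tilde u$ belong to $\cP_0$. Apply Theorem \ref{t:prekopa} with $\tau=4(k+2)/r_1^2$. It gives a probability measure $\varpi$ such that
\[
\varpi(N)\geq2^{-k-2},\qquad N=\{w\leq-r_1^2/4\}\cap\{\tilde u\leq-r^2/2\}.
\]
The set $N$ lies within distance $L$ of $b$, and $\psi_0=\Phi$ on $B_{2L}(b)$. So \eqref{e:mean}, applied to $\ell-\Phi$, gives
\begin{equation}\label{e:density}
\varpi\leq\frac{C\,\nu}{\nu(B_{r_1}(v))}\quad\text{on }B_{r_1}(v),\qquad v\in N .
\end{equation}
Together with \eqref{e:well}, this yields $\varpi(N\cap B_{r_1}(v))\leq Ce^{-d(b,v)/2r_1}$.

Sum this over a maximal $r_1$-separated subset of $N$. Such a set has at most $Cj^{2n}$ points within distance $jr_1$ of $b$. We can therefore fix $R_1$, independently of $R$, so that $\varpi(N\cap B_r(b))\geq2^{-k-3}$. By \eqref{e:density} and volume doubling, $\nu(N\cap B_r(b))\geq c\,\nu(B_r(b))$.

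The left side of \eqref{e:localized} is thus at least $cr^2$, with $c$ independent of $R$. For large $R$ we conclude that $\fint_{B_r(b)}(M-u)\,d\nu\geq c\delta$.
\end{proof}

\begin{corollary}\label{c:holder}
There is $\alpha>0$ such that, for $u\in\cU$, $c\in\R$, $0<\kappa<1$ and small $r$,
\begin{gather}
\osc_{B_{\kappa r}(v)}u\leq C\kappa^\alpha\Big(\osc_{B_r(v)}u+r^2\Big),\label{e:holder}\\
\osc_{B_r(v)}u\leq C\fint_{B_{Cr}(v)}|u-c|\,d\nu+Cr^2.\label{e:osc}
\end{gather}
A well of radius $r$ at $v$ satisfies
\begin{equation}\label{e:wellpoint}
w\geq-r^2/4\quad\text{outside }B_{Cr}(v).
\end{equation}
The map $F$ is a homeomorphism, and $F^{-1}$ is locally H\"older continuous.
\end{corollary}

\begin{proof}
Let $M$ be the supremum of $u$ on $B_{R'r}(v)$, where $R'=R+8$. Apply Proposition \ref{p:harnack} at the points of $B_r(v)$, and then use \eqref{e:weak} on $B_{2r}(v)$. This gives
\[
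M-\inf_{B_r(v)}u\leq C\Big(M-\sup_{B_r(v)}u\Big)+Cr^2 .
\]
Hence $\osc_{B_r}u\leq C(\osc_{B_{R'r}}u-\osc_{B_r}u)+Cr^2$, and \eqref{e:holder} follows by iteration. For \eqref{e:osc}, use Proposition \ref{p:harnack} with the upper bound $M$ supplied by \eqref{e:mean}. For \eqref{e:wellpoint}, suppose that $w(v')<-r^2/4$. By \eqref{e:holder}, $w<-r^2/8$ on $B_{cr}(v')$. Then \eqref{e:well} forces $d(v,v')\leq Cr$.

Finally, let $I_Z$ be the ideal of a stratum $Z$ of $\sum E_i$. For large $m$, the sheaves $I_Z(-mD)$ and $\mathcal O_Y(-mD)$ are generated by regular functions on $X^\circ$. So $v\mapsto v(I_Z)$ is a difference of two Fubini--Study functions, and hence of two elements of $\cU$. By \eqref{e:holder}, it is locally H\"older continuous for $d$. These finitely many functions determine the cone containing $v$ and the coordinates of $v$. They therefore define a piecewise linear embedding of $\cC$, and the last assertion follows.
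\end{proof}

\section{Proof of the cylinder theorem}\label{s:cylinder}

We now identify $W$ with $(\cC,d,\nu)$. It remains to compute $d$.

\begin{lemma}\label{l:upper}
Let $v,v'$ be interior points of the same $k$-dimensional cone, at which $\Phi$ is differentiable. Then
\[
d(v,v')^2\leq\tfrac12\langle\nabla\Phi(v)-\nabla\Phi(v'),\,v-v'\rangle .
\]
\end{lemma}

\begin{proof}
Let $f_i$ be the distance from points converging to $v$. Then $i\p f_i\wedge\bar\p f_i\leq\frac12\ddb\vf_{T_i}$. In a chart, average $f_i$ and $\vf_{T_i}$ over the tori $\{|w_j|^2=e^{-T_ix_j}\}$ and over $\{|y|\leq\frac12\}$. We obtain functions $\bar f_i(x)$ and $\bar\vf_i(x)$, which converge in $L^1_{loc}$ to $d(v,\cdot)$ and $\Phi$.

For $e\in\R^k$, evaluate the inequality on the field $\sum e_jw_j\p_{w_j}$. Jensen's inequality gives $(\p_e\bar f_i)^2\leq\frac12\p_e^2\bar\vf_i$. Mollify, let $i\to\infty$, and integrate along the segment from $v$ to $v'$, with $e=v'-v$. Then remove the mollification.
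\end{proof}

Since $\Phi$ is locally Lipschitz on $\cC$, we get $d(v,v')\leq C\|v-v'\|^{1/2}$ locally. The lemma also shows that $v\in(\cC,d)$ is a Lipschitz function of Minty's parameter $v+\nabla\Phi(v)\in\R^k$. Hence $(\cC,d)$ has locally finite $k$-dimensional Hausdorff measure.

\begin{proposition}\label{p:hessian}
For almost every $v\in\cC$, we have $D^2\Phi(v)>0$ and \eqref{e:hessian} holds.
\end{proposition}

\begin{proof}
\emph{Step 1: the tangent cone.} By Alexandrov's theorem, $\Phi$ is twice differentiable almost everywhere. Write $P_v(e)=\frac12D^2\Phi(v)(e,e)$. By Kirchheim's theorem \cite{Kir}, a Lipschitz map from an open subset of $\R^k$ to a metric space is metrically differentiable almost everywhere. Apply this in Minty's parameter, noting that $v$ is a Lipschitz function of this parameter for the Euclidean distance too. For almost every $v$ we obtain a seminorm $N_v$ such that
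\[
d(v+e,v+e')=N_v(e-e')+o(\|e\|+\|e'\|).
\]
Lemma \ref{l:upper} gives $N_v^2\leq P_v$.

By Caccioppoli's inequality and (A2), every $u\in\cU$ belongs to $W^{1,2}_{loc}(W)$. The Poincar\'e inequality and \eqref{e:osc} show that $\osc_{B_r(v)}u=O(r)$ wherever the local maximal function of $|\nabla u|^2$ is finite. Apply this to the functions $v(I_Z)$ from Corollary \ref{c:holder}. For almost every $v$, we get $\|v'-v\|\leq C_vd(v,v')$ for $v'$ near $v$.

So $N_v$ is a norm, and the linear rescalings at $v$ identify the tangent cone of $W$ with $(\R^k,N_v)$, carrying Lebesgue measure. By the splitting theorem in (A2), $N_v$ is Euclidean.

\emph{Step 2: affine functions with the right slope.} Choose a countable dense set of Fubini--Study functions $\psi^l\in\cP$. Near almost every $v$, each $\psi^l$ is affine. We claim that $\nabla\Phi(v)$ lies in the convex hull of the vectors $\nabla\psi^l(v)$ for almost every $v$.

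Suppose that this fails on a set $B$ of positive measure. Choose measurably a unit vector $e(v)$, for $v\in B$, with $e(v)\cdot\nabla(\psi^l-\Phi)(v)\leq0$ for all $l$. Gradients of convergent convex functions converge almost everywhere. So every $u\in\cU$ satisfies $e\cdot\nabla u\leq0$ almost everywhere on $B$.

Let $v$ be a point as in Step 1 which is also a density point of $B$ and a point of approximate continuity of $e$. Let $w_r$ be a well of radius $r$ at $v$. The functions $r^{-2}w_r(v+rx)$ take values in $[-1,0]$. They become convex on adding the second-order rescalings of $\Phi$, which converge to $P_v$. Hence they subconverge locally uniformly to a function $w_0$, and their gradients converge in $L^1_{loc}$. It follows that $w_0$ is nonincreasing in the direction $e(v)$. But $w_0(0)=-1$, and $w_0\geq-\frac14$ outside a compact set by \eqref{e:wellpoint}. This contradiction proves the claim.

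\emph{Step 3.} By Step 2, for almost every $v$ there is $\psi\in\cP$ which agrees near $v$ with the tangent plane of $\Phi$. Then $u=\psi-\Phi$ satisfies $r^{-2}u(v+rx)\to-P_v(x)$. Approximate $u$ by $\omega$-psh functions, and take a diagonal sequence of the rescaled manifolds $(U^*,r^{-2}\omega)$. Lemma \ref{l:flat} gives $P_v\leq N_v^2$. Hence $P_v=N_v^2$, which is positive definite.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:cylinder}]
Item (3) is Proposition \ref{p:Phi}.

We first show that $d$ is independent of the sequence and of $\omega$. Let $d'$ be another limit distance on $\cC$. The class $\cU$ and the measure $\nu$ are the same for both. Let $w$ be a well of radius $r$ at $v$ for $d$. By \eqref{e:holder} for $d'$, we have $w<-r^2/2$ on the $d'$-ball of radius $cr$ about $v$. By \eqref{e:wellpoint}, this ball lies in $B_{Cr}(v)$. Since $d'$ is a length metric, $d\leq Cd'$.

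By (A3), almost every pair of points is joined by a minimizing $d'$-geodesic along which \eqref{e:hessian} holds at almost every time, for both distances. Such a curve is $d$-Lipschitz, and its two speeds agree almost everywhere. Hence $d\leq d'$, and by symmetry $d=d'$. The same argument applies when the scales $T_i$ are replaced by $\lambda T_i$, which composes $F$ with a dilation. So the dilations of $\cC$ are isometries.

Next we split off a line. Put $\Sigma=\{\Phi=0\}$ and $d_\Sigma=d|_\Sigma$, and let $\mathrm{pr}:\cC\to\Sigma$ be the radial projection. The function $s=-\Phi/\sqrt{2(n+k)}$ is $d$-Lipschitz by Theorem \ref{t:complete}. Lemma \ref{l:upper} gives $d(v,\lambda v)^2\leq\frac{n+k}2(\lambda-1)^2/\lambda$, so the rays are $1$-Lipschitz in $s$. Therefore $d$ is bi-Lipschitz equivalent to the product distance
\[
\hat d(v,v')^2=|s(v)-s(v')|^2+d_\Sigma(\mathrm{pr}\,v,\mathrm{pr}\,v')^2 .
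\]
Let $\mathcal G$ be the set where Proposition \ref{p:hessian} holds. It is invariant under dilations. On $\mathcal G$, homogeneity gives
\[
D^2\Phi(v)(v,v)=n+k,\qquad D^2\Phi(v)(v,e)=-d\Phi(e).
\]
So $\frac12D^2\Phi$ is the orthogonal sum of $ds^2$ and its restriction to $\ker d\Phi$. Hence $\hat d(v,v')/d(v,v')\to1$ as $v'\to v\in\mathcal G$.

Take a minimizing $d$-geodesic $\sigma$, of constant speed, which lies in $\mathcal G$ at almost every time. Its lengths for $d$ and $\hat d$ agree, so (A3) gives $\hat d\leq d$. In particular $\mathrm{pr}$ is $1$-Lipschitz, and $\Sigma$ is a length space.

For the reverse inequality, choose $\sigma$ with endpoints close to $\mathrm{pr}\,v$ and $\mathrm{pr}\,v'$. Consider the curve with proj\-ec\-tion $\mathrm{pr}\circ\sigma$ along which $s$ changes linearly from $s(v)$ to $s(v')$. It is Lipschitz and lies in $\mathcal G$ at almost every time. So its $d$-length equals its $\hat d$-length, which is at most $(|s(v)-s(v')|^2+\mathrm{length}(\sigma)^2)^{1/2}$. Hence $d\leq\hat d$.

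The dilation by $\lambda$ multiplies $\nu$ by $\lambda^{-n}$ and translates $s$ by $(\frac{n+k}2)^{1/2}\log\lambda$. Thus $\nu=e^{-hs}ds\otimes\nu_\Sigma$. This proves (1) and (4).

The bi-H\"older bounds in (2) are Corollary \ref{c:holder} and Lemma \ref{l:upper}. We have seen that $\dim_H(\cC,d)\leq k$. Equality holds because, by \eqref{e:hessian}, the identity map is bi-Lipschitz on a set of positive Lebesgue measure. So $\dim_H\Sigma=k-1$.

Finally, the functions $\vf_T$ are uniformly Lipschitz, so they converge to $\Phi$ locally uniformly in the Gromov--Hausdorff sense. The distance from any point of a level set of $-\vf/\sqrt{2(n+k)}$ to the level set one unit lower therefore tends to $1$. This gives the asymptotics of $\mathbf r$. By Proposition \ref{p:C0}, $\nu_T\{\rho>aT\}\leq Ca^{-n}$. Hence $\nu_T\{\rho>T\}\to\nu\{|v|>1\}$, which completes (5).
\end{proof}

\section{Proof of the Liouville theorem}\label{s:liouville}

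Variables cannot be separated on the cusp, but they can be separated on its limit. The space $\Sigma$ inherits volume doubling and the Poincar\'e inequality from $\R\times\Sigma$. So it has a discrete spectrum $0=\lambda_0<\lambda_1\leq\cdots$. On the cylinder, the coefficient $u_l(s)$ of a harmonic function along the $l$-th eigenfunction satisfies
\begin{equation}\label{e:ODE}
u_l''-hu_l'-\lambda_lu_l=0 .
\end{equation}
For $l\geq1$, neither characteristic root lies in $(\gamma_-,\gamma_+)$. For $l=0$, the solutions are $c+c'e^{hs}$, and the flux is a nonzero multiple of $c'$.

\begin{proof}[Proof of Theorem \ref{t:liouville}]
On the cusp, put $s=-\vf/\sqrt{2(n+k)}$, so that $s\sim\mathbf r$. Let $O_j$ be the oscillation of $u$ on $\{j\leq s\leq j+2\}$, and set
\[
\gamma_*=\limsup_{j\to\infty}j^{-1}\log O_j<\gamma_+ .
\]
It suffices to prove that $\gamma_*\leq\gamma_-$, since we can then sum the oscillations.

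Suppose that $\gamma_*>\gamma_-$, and choose $\epsilon>0$ with $[\gamma_*-\epsilon,\gamma_*+\epsilon]\subset(\gamma_-,\gamma_+)$. Let $m_i\to\infty$ realize the upper limit, and let $j_i$ maximize $O_je^{-\gamma_*j-\epsilon|j-m_i|}$ over $j$. Then $j_i\to\infty$, and
\[
O_{j_i+j}\leq O_{j_i}\,e^{\gamma_*j+\epsilon|j|}
\]
for all $j$ for which the left side is defined.

Pick $p_i$ with $s(p_i)=j_i$. By Theorem \ref{t:cylinder} and (A4), the functions $(u-u(p_i))/O_{j_i}$ subconverge to a harmonic function $u_\infty$ on $\R\times\Sigma$. It has zero flux. After a translation, its oscillation on $[j,j+2]\times\Sigma$ is at most $e^{\gamma_*j+\epsilon|j|}$ for all $j\in\mathbb Z$, with equality at $j=0$.

Letting $j\to\pm\infty$ in \eqref{e:ODE}, we see that all coefficients of $u_\infty$ with $l\geq1$ vanish. The zero mode is constant because the flux is zero. So $u_\infty$ is constant, which is a contradiction.

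On a complete manifold with this single end, the flux vanishes by the divergence theorem. Since $\gamma_-<0$, the function $u$ tends to a constant at infinity. It is then constant by the maximum principle.
\end{proof}

\appendix
\section{Some facts on Ricci curvature}\label{s:appendix}

The following results concern manifolds of a fixed dimension with $\Ric\geq-g$, and their pointed measured Gromov--Hausdorff limits. None of them requires noncollapsing.

\begin{enumerate}
\item[(A1)] (Mean value inequalities \cite{SC}.) Let $f\geq0$ on a ball $B_{3r}$ with $r\leq1$. If $\Delta f\geq-Ar^{-2}f-B$, then $\sup_{B_{r/2}}f\leq C_A(\fint_{B_r}f+Br^2)$. If $\Delta f\leq B$, then $\fint_{B_r}f\leq C(\inf_{B_r}f+Br^2)$.
\item[(A2)] (Cheeger--Colding \cite{CC}.) Limit spaces satisfy the Bishop--Gromov and local Poincar\'e inequalities, and the Dirichlet energy is lower semicontinuous under convergence. If the lower Ricci bounds tend to zero, then every line in the limit splits off isometrically. If moreover the limit is $\R^k$, then on each ball its coordinates are limits of harmonic functions $f^a$ with
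\[
|\nabla f^a|\leq C,\qquad \fint|\nabla^2f^a|^2+|\langle\nabla f^a,\nabla f^b\rangle-\delta_{ab}|\to0 .
\]
\item[(A3)] (Segment inequality \cite{CC}.) Given a null set in a limit space, almost every pair of points is joined by a minimizing geodesic that meets it in a set of length zero.
\item[(A4)] (Stability \cite{AH}.) Locally uniformly bounded functions with a fixed constant Laplacian subconverge, locally uniformly and strongly in $W^{1,2}_{loc}$, to a function with the same Laplacian. In Section \ref{s:liouville} this is applied to $u$ and to $s$, and it shows that the flux passes to the limit.
\end{enumerate}

\begin{lemma}\label{l:flat}
Let $(M_j,\omega_j,q_j)$ be K\"ahler $n$-folds with $\Ric\geq-o(1)$, converging to $\R^k$ with Lebesgue measure. Suppose that $\omega_j$-psh functions $u_j$ converge in $L^1_{loc}$ to $-P$, where $P\geq0$ is a quadratic form. Then $P(e)\leq|e|^2$.
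\end{lemma}

\begin{proof}
Replace $u_j$ by $\max(u_j,-A)$, with $A>\sup_{B_{10}}P$. By (A1) and Caccioppoli's inequality, $u_j$ and $\fint|\nabla u_j|^2$ are bounded on $B_3(q_j)$. Let $f=(f^a)$ be as in (A2), and put $V=\nabla f^1$. Plurisubharmonicity gives
\begin{equation}\label{e:pshV}
2|V|^2+\nabla^2u_j(V,V)+\nabla^2u_j(JV,JV)\geq0 .
\end{equation}
Let $\xi$ be $V$ or $JV$. Since $J$ is parallel, $\fint|\nabla\xi|^2\to0$. By the Poincar\'e inequality, $\xi f$ subconverges in $L^2$ to a constant vector $e_\xi$, and $e_V=e_1$. Let $\chi\geq0$ be smooth, supported in the unit ball of $\R^k$, and of integral one. Integrating by parts twice, with the normalized measures, we get
\[
\int(\chi\circ f)\,\nabla^2u_j(\xi,\xi)=\int u_j\,\xi\xi(\chi\circ f)+o(1)\to-\int P\,\p_{e_\xi}^2\chi=-2P(e_\xi).
\]
So \eqref{e:pshV} yields $P(e_1)+P(e_{JV})\leq1$. The unit vector $e_1$ is arbitrary and $P\geq0$, which proves the lemma.
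\end{proof}

\end{document}
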